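\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\allowdisplaybreaks

\title{Boundary Layers and Rarefaction Waves of Nonlinear Schr\"odinger Equations Driven by a Wave-Maker in a Half Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the long-time behavior of the defocusing nonlinear Schr\"odinger equation with nonlinearity $|u|^{p-2}u$, $p\ge3$, in a half plane, when the Dirichlet data approach a plane wave $ae^{i(\xi x-\omega t)}$. No smallness, damping or integrability is assumed. If $\omega\ne\xi^2$, every $H^1$ solution that is periodic in $x$ converges near the boundary to one explicit time-periodic wave, which does not depend on the initial data. If $\omega>\xi^2$, the solution is described on the whole domain, up to an error of bounded energy, by a plane wave or a sonic boundary layer followed by a rarefaction wave. The radiated mass flux saturates at an explicit critical amplitude. For $\omega\neq\xi^2$ the limiting wave also attracts all its $H^1$ perturbations in the half plane, without periodicity. The main tool is a relative energy identity in which the Neumann value acts as a dissipation.
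\end{abstract}

\section{Introduction}

We study the initial-boundary-value problem (IBVP) for the defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{1.1}
\left\{\begin{array}{l}
iu_t+u_{xx}+u_{yy}-|u|^{p-2}u=0,\qquad x\in\R,\ y>0,\ t>0,\\
u(x,y,0)=\varphi(x,y),\qquad u(x,0,t)=h(x,t),
\end{array}\right.
\end{equation}
where $3\le p<\infty$. The boundary value $h$ models a wave-maker along $y=0$. Ran, Sun and Zhang \cite{RSZ} developed the well-posedness theory of \eqref{1.1} with the aim of predicting the waves that such a device generates. We make this prediction for the basic signal
\[
h(x,t)\approx ae^{i(\xi x-\omega t)}\quad(t\to\infty),\qquad a>0,\quad \xi,\omega\in\R .
\]
This signal can supply mass and energy for all time, so the solution need not be a perturbation of a linear wave, nor remain bounded in $H^1$.

Well-posedness has been studied extensively; see \cite{SB,Holmer,BSZ,RSZ,Aud,HM,FLL}. Much less is known about whether periodic forcing leads to an eventually periodic response. There are results for damped equations with small data \cite{BSZ03} and for linear equations \cite{BW,MMH}. For the cubic NLS equation on a half line, which is integrable, the Riemann--Hilbert method gives detailed asymptotics, provided that the unknown Neumann value is assumed to be asymptotically periodic \cite{BIK}; see \cite{LF} for necessary conditions and perturbative expansions. In the defocusing cubic case, Lenells \cite{Len} reduced the possible single-exponential limits of the Neumann value to five families. Solutions realizing some of these limits were constructed in \cite{Len2} and by Fromm, Lenells and Quirchmayr \cite{FLQ}. The latter work is the closest to ours. It treats step-like data for the cubic equation on the line by inverse scattering, finds a plane wave followed by a rarefaction wave, and restricts these solutions to a half line. Here the initial and boundary data are prescribed, the space dimension is two, and the power $p\ge3$ is arbitrary.

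We first describe the limiting wave. Put $\nu=\omega-\xi^2$, $\nu_+=\max\{\nu,0\}$, $m=(p-2)/2$, and
\begin{equation}\label{1.2}
a_*=\Big(\frac{4\nu_+}{p+2}\Big)^{\frac1{p-2}},\qquad a_\infty=\min\{a,a_*\},\qquad
k_\infty=\sqrt{\nu_+-a_\infty^{2m}},\qquad J=a_\infty^2k_\infty .
\end{equation}
Let $\Psi(\rho)=\int_{a_\infty^2}^{\rho}(s^m-\nu+J^2s^{-2})\,ds$. If $a\le a_*$, let $R\equiv a$. If $a>a_*$, let $R(y)$ solve $R'=-\sqrt{\Psi(R^2)}$ with $R(0)=a$. Define
\begin{equation}\label{1.3}
\Phi(y)=R(y)\exp\Big(iJ\int_0^yR^{-2}\Big),\qquad\text{so that}\qquad \Phi'(0)=-\sqrt{\Psi(a^2)}+\frac{iJ}{a}.
\end{equation}
Then $e^{i(\xi x-\omega t)}\Phi(y)$ solves the NLS equation (see Lemma \ref{l2.1}). There are three regimes.
\begin{itemize}
\item If $\nu>0$ and $a\le a_*$, then $\Phi=ae^{ik_\infty y}$ is an outgoing plane wave.
\item If $\nu>0$ and $a>a_*$, then $\Phi$ is a boundary layer. Its amplitude decreases to $a_*$, the amplitude at which the flow speed equals the speed of sound.
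\item If $\nu\le0$, then $\Phi$ is positive and decreases to zero.
\end{itemize}

Let $\Omega=\Sigma\times\R^+$, where $\Sigma$ is either $\R$ or a circle $\R/\ell\Z$ with $\xi\ell\in2\pi\Z$. We consider two classes of initial data, each with a background $U(y)$.
\begin{itemize}
\item[(A)] $\Sigma=\R/\ell\Z$, $\varphi\in H^1(\Omega)$, and $U=0$.
\item[(B)] $\Sigma=\R$ or $\R/\ell\Z$, $\varphi-e^{i\xi x}\Phi\in H^1(\Omega)$, and $U=\Phi$.
\end{itemize}
Class (A) includes a medium initially at rest. It also includes the half-line problem, as the case of data independent of $x$. The boundary data have the form $h=e^{i(\xi x-\omega t)}(a+h_1)$. We always assume that $\varphi(x,0)=h(x,0)$ and that $h_1\in H^j(\Sigma\times(0,T))$ for all finite $j$ and $T$. The only hypothesis as $t\to\infty$ is
\begin{equation}\label{1.4}
h_1\in H^1(\Sigma\times\R^+).
\end{equation}

\begin{defn}\label{d1.1}
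A solution of \eqref{1.1} on $[0,T]$ is a distributional solution with the given initial value and trace such that $u-e^{i(\xi x-\omega t)}U\in C([0,T];H^1(\Omega))$ and $u\in L^q(0,T;L^\infty(\Omega))$ for all $q<\infty$. It is global if this holds for every $T$.
\end{defn}

Our first result is eventual periodicity for data of any size.

\begin{thm}\label{t1.2}
Let $p\ge3$, $a>0$ and $\nu\ne0$. Assume \eqref{1.4} and either (A) or (B). Then \eqref{1.1} has a unique global solution, and
\begin{itemize}
\item[(i)] $\displaystyle\int_0^\infty\!\!\int_\Sigma\big|u_y(x,0,t)-\Phi'(0)e^{i(\xi x-\omega t)}\big|^2\,dx\,dt<\infty$;
\item[(ii)] $\displaystyle\lim_{t\to\infty}\big\|u(t)-e^{i(\xi x-\omega t)}\Phi\big\|_{H^s(\Sigma\times(0,L))}=0$ for all $0\le s<1$ and $0<L<\infty$.
\end{itemize}
\end{thm}

For $\nu>0$ we also determine how the wave invades the medium. Set
\[
c_\infty=\sqrt{m/2}\;a_\infty^m,\qquad s_1=2(k_\infty-c_\infty),\qquad s_2=2k_\infty+4c_\infty/m .
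\]
Since $k_\infty^2-c_\infty^2=\nu-\frac{m+2}2a_\infty^{2m}$, we have $s_1\ge0$, with equality exactly when $a\ge a_*$. Let $\vartheta(s)$ be the continuous function that is $0$ for $s\le s_1$, affine on $[s_1,s_2]$, and $1$ for $s\ge s_2$. The amplitude and the wave number of the rarefaction wave are
\[
A(s)=a_\infty(1-\vartheta(s))^{1/m},\qquad K(s)=k_\infty+\frac{2c_\infty}{m}\vartheta(s).
\]

\begin{thm}\label{t1.3}
Let $p\ge3$, $a>0$ and $\nu>0$. Assume \eqref{1.4} and (A). Then
\begin{equation}\label{1.5}
\sup_{t\ge1}\int_\Omega\Big(|u_x-i\xi u|^2+|u_y-iK(y/t)u|^2+\big(|u|^{p/2}-A(y/t)^{p/2}\big)^2\Big)\,dx\,dy<\infty .
\end{equation}
Moreover, as $t\to\infty$,
\begin{equation}\label{1.6}
\|u(t)\|_{L^2(\Omega)}^2=2\ell Jt+O(\sqrt t),\qquad\text{and}\qquad J=\max_{0\le b\le a}b^2\sqrt{(\nu-b^{p-2})_+}\,.
\end{equation}
\end{thm}

The energy of the wave in \eqref{1.5} grows like $t$, while that of the error stays bounded. By \eqref{1.6}, raising the amplitude beyond $a_*$ does not increase the radiated flux. For $p=4$ in one dimension, after the rescaling $u\mapsto u/\sqrt2$, formula \eqref{1.3} picks one member of the list in \cite{Len} for each amplitude and frequency.

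At the threshold frequency we obtain convergence only in the mean.

\begin{thm}\label{t1.4}
Let $p\ge3$, $a>0$ and $\nu=0$. Assume \eqref{1.4} and (A). Then \eqref{1.1} has a unique global solution, and
\[
\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_\Sigma\big|u_y(x,0,t)+\sqrt{2/p}\;a^{p/2}e^{i(\xi x-\omega t)}\big|^2\,dx\,dt=0 .
\]
\end{thm}

We do not treat the focusing equation or signals with several frequencies.

The idea of the proof is to compare $u$ with a reference wave whose wave number increases with $y$. The relative energy is then dissipated both in the interior and at the wave-maker, and the boundary dissipation is the square of the error in the Neumann value. For class (A) we construct a reference wave that joins $\Phi$ to the vacuum with an error integrable in time. When $\nu<0$ the dissipation vanishes, and we replace it by a weighted momentum inequality. A Carleman estimate then carries the convergence from the boundary to the interior.

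Several ingredients come from other settings. The relative energy method is due to Dafermos and DiPerna \cite{Daf,DiP}; for Schr\"odinger and Korteweg fluids see \cite{LZ,GLT}. Factoring out the stationary amplitude is the device of Lassoued and Mironescu \cite{LM}. The superposition of a boundary layer and a smoothed rarefaction wave is modeled on the viscous inflow problem of Matsumura and Nishihara \cite{MN}. Section 5 is a Morawetz, or virial, argument; compare \cite{KMM} for small solutions.

Section 2 contains the formulation and the local theory. The relative energy identity and the reference wave are given in Section 3. Sections 4 and 5 treat $\nu\ge0$ and $\nu<0$, respectively, and Section 6 proves Theorem \ref{t1.2}(ii).

\section{Formulation of the problem}

Write $u=e^{i(\xi x-\omega t)}\tilde u(x-2\xi t,y,t)$, transform the data accordingly, and drop the tildes. The hypotheses are preserved, and \eqref{1.1} becomes
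\begin{equation}\label{2.1}
iu_t+\Delta u+\nu u=F(u):=|u|^{2m}u,\qquad u|_{y=0}=h=a+h_1,\qquad u(0)-U\in H^1(\Omega).
\end{equation}
We use this form from now on. The norms of $L^2(\Omega)$ and $L^2(\Sigma)$ are $\|\cdot\|$ and $\|\cdot\|_\Sigma$, and integrals over $\Sigma$ are taken at $y=0$. We write $X\simeq Y$ if $X/Y$ lies between two positive constants.

\begin{lemma}\label{l2.1}
The function $R$ is smooth, positive and nonincreasing on $[0,\infty)$. With $\sigma=R'/R$ and $k_s=J/R^2$,
\begin{equation}\label{2.2}
R''/R=k_s^2+R^{2m}-\nu,\qquad k_s'=-2\sigma k_s\ge0 .
\end{equation}
Hence $\Phi''+\nu\Phi=F(\Phi)$. If $\nu>0$, then $R\ge a_\infty>0$ and
\begin{equation}\label{2.3}
|\partial_y^j(R-a_\infty)|\le C(1+y)^{-2-j},\qquad j=0,1,2 .
\end{equation}
If $\nu=-\mu^2$ with $\mu>0$, then for some $y_0>0$,
\begin{equation}\label{2.4}
R^{2m}=\frac{(m+1)\mu^2}{\sinh^2\eta},\qquad\sigma=-\mu\coth\eta,\qquad\eta=m\mu(y+y_0).
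\end{equation}
\end{lemma}

\begin{proof}
The case $a\le a_*$ is immediate from \eqref{1.2}. Otherwise $R''=R\Psi'(R^2)$, which gives \eqref{2.2}. If $a>a_*>0$, then $2J^2=ma_*^{2m+4}$, so
\[
\Psi(a_*^2)=\Psi'(a_*^2)=0,\qquad\Psi''(\rho)=m\rho^{-3}(\rho^{m+2}-a_*^{2m+4}).
\]
Thus $-R'\simeq(R-a_*)^{3/2}$ and $R''\simeq(R-a_*)^2$, and \eqref{2.3} follows. If $\nu\le0$, then $\sigma^2=-\nu+R^{2m}/(m+1)$. Integration gives \eqref{2.4} for $\nu<0$, and a multiple of $(y+y_0)^{-1/m}$ for $\nu=0$.
\end{proof}

We include the local theory, since our data do not decay in $x$.

\begin{prop}\label{p2.2}
In each of the cases (A) and (B), problem \eqref{2.1} has a unique maximal solution. If its existence time is finite, then $\|u(t)-U\|_{H^1}$ is unbounded.
\end{prop}

\begin{proof}
Suppose that $v_0$ is defined on $\Sigma\times\R$ and has frequencies at most $N\ge1$. Bernstein's inequality in $x$ and the one-dimensional $L^4_tL^\infty_y$ Strichartz estimate give $\|e^{it\Delta}v_0\|_{L^4_tL^\infty_{xy}}\le CN^{1/2}\|v_0\|_{L^2}$. Also $\|e^{it\Delta}v_0\|_{L^\infty_{txy}}\le CN\|v_0\|_{L^2}$. The bound in $L^q_tL^\infty_{xy}$ is therefore $CN^{1-2/q}\|v_0\|_{L^2}$. By dyadic summation and odd reflection, the Dirichlet group maps $H^1_0(\Omega)$ into $L^q_tL^\infty_{xy}$ for $4\le q<\infty$.

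Let $H=U+(h-U(0))\chi(y)$, where $\chi\in C_c^\infty(\R)$ and $\chi(0)=1$. Then $v=u-H$ has zero trace and solves
\[
iv_t+\Delta v=\mathcal N(v)+S,\qquad \mathcal N(v)=F(H+v)-F(H)-\nu v,
\]
where $S=F(H)-(i\partial_t+\Delta+\nu)H\in C^1([0,\infty);L^2)$. The Duhamel integral of $S$ lies in $C_t(H^2\cap H^1_0)$, by an integration by parts in time. Since $p\ge3$, with $M=1+\|v\|_{L^\infty}+\|w\|_{L^\infty}$ we have
\[
\|\mathcal N(v)-\mathcal N(w)\|_{H^1_0}\le CM^{p-2}\|v-w\|_{H^1}+CM^{p-3}\|w\|_{H^1}\|v-w\|_{L^\infty}.
\]
The contraction principle thus applies in $C_tH^1_0\cap L^{2p}_tL^\infty_{xy}$. For initial times in a bounded set, the time step depends only on the $H^1$ norm of the data. The remaining exponents $q$ follow from Duhamel's formula.
\end{proof}

Next, let $v\in C^1_tH^2$ solve $iv_t+\Delta v=W$, and let $w(y)$ be real and bounded, with bounded derivatives. The multipliers $\bar v$ and $2w\bar v_y+w'\bar v$ give the usual identities
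\begin{align}
\frac d{dt}\|v\|^2&=2\im\int_\Omega\bar vW+2\im\int_\Sigma\bar vv_y,\label{2.5}\\
\frac d{dt}\int_\Omega w\im(\bar vv_y)&=\int_\Omega\Big(2w'|v_y|^2-\tfrac12w'''|v|^2+\re\big[\overline W(2wv_y+w'v)\big]\Big)\nonumber\\
&\quad+\int_\Sigma\Big(w\big(|v_y|^2-|v_x|^2-\im(\bar vv_t)\big)+w'\re(\bar vv_y)-\tfrac12w''|v|^2\Big).\label{2.6}
\end{align}

To apply such identities to $v=u-U$, fix $T$ below the maximal existence time. Let $v^\varepsilon$ be a mollification of $v$ in $(x,t)$ that uses only later times, and put $u^\varepsilon=U+v^\varepsilon$. By the equation, $v^\varepsilon\in C^1([0,T];H^2)$ and
\begin{equation}\label{2.7}
iu^\varepsilon_t+\Delta u^\varepsilon+\nu u^\varepsilon=F(u^\varepsilon)+\mathcal R^\varepsilon,\qquad\mathcal R^\varepsilon=F(u)^\varepsilon-F(u^\varepsilon).
\end{equation}
Here $v^\varepsilon\to v$ in $C_tH^1$, and $u^\varepsilon$ is bounded in every $L^q_tL^\infty_{xy}$, $q<\infty$. It follows that $\mathcal R^\varepsilon\to0$ in $L^2_tH^1$. Indeed, $F(u)-F(U)\in L^2_tH^1$, so $F(u)^\varepsilon-F(u)\to0$ in this space. For $F(u^\varepsilon)-F(u)$, use dominated convergence at the times when $\|u\|_{L^\infty}+\|u^\varepsilon\|_{L^\infty}\le M$; the other times contribute $O(1/M)$.

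Now apply \eqref{2.6} with $w=1$ to $v^\varepsilon-v^{\varepsilon'}$. This shows that $u^\varepsilon_y|_{y=0}-U'(0)$ converges in $L^2(\Sigma\times(0,T))$, and the limit defines the Neumann value. Hence \eqref{2.5} and \eqref{2.6} hold for $v=u-U$ with $W=F(u)-F(U)-\nu v$. All differential identities are understood in time-integrated form.

\section{Identities and estimates for the relative energy}

For $\rho,r\ge0$, let
\[
G(\rho|r)=\frac{\rho^{m+1}-r^{m+1}}{m+1}-r^m(\rho-r).
\]
With $f=r^m$, this is a $C^1$ function of $(\rho,f)$, and
\begin{equation}\label{3.1}
\partial_\rho G=\rho^m-f,\qquad\partial_fG=r-\rho,\qquad\rho(\rho^m-f)=(m+1)G+mf(\rho-r).
\end{equation}
Homogeneity and Taylor expansion at $\rho=r$ give
\begin{equation}\label{3.2}
G(\rho|r)\simeq(\rho^{p/4}-r^{p/4})^2,\qquad\text{hence}\qquad\rho\le C(1+G(\rho|r))\ \text{ for }r\le a^2 .
\end{equation}

We compare $u$ with a reference pair $(k,f)$ of functions of $(y,t)$. In case (B), it is the stationary pair $(k_s,R^{2m})$.

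In case (A) with $\nu>0$, it is constructed as follows. Let $\kappa=m/(2m+4)$, so that $\kappa(s_2-s_1)=c_\infty$. Fix a smooth nondecreasing function $\Lambda$ with $\Lambda(\eta)=0$ for $\eta\le1$ and $\Lambda(\eta)=\eta$ for $\eta\ge2$. Fix $t_0\ge1$ with $(s_2-s_1)t_0^{2/3}>4$, and put
\[
\tau=t+t_0,\qquad\eta_1=\frac{y-s_1\tau}{\tau^{1/3}},\qquad\eta_2=\frac{s_2\tau-y}{\tau^{1/3}},
\]
\[
z(y,t)=\begin{cases}\kappa\tau^{-2/3}\Lambda(\eta_1),&2y\le(s_1+s_2)\tau,\\
c_\infty-\kappa\tau^{-2/3}\Lambda(\eta_2),&2y\ge(s_1+s_2)\tau.\end{cases}
\]
Then $z$ is smooth. It equals $c_\infty\vartheta(y/\tau)$ outside two intervals of length $2\tau^{1/3}$, and
\begin{equation}\label{3.3}
0\le z\le c_\infty,\qquad0\le z_y\le C/\tau,\qquad z\le Cy/\tau,\qquad z=0\ \text{ for }y\le\tau^{1/3}.
\end{equation}
The last two properties use $s_1\ge0$. This is where the restriction $a_\infty\le a_*$ enters. Define
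\begin{equation}\label{3.4}
c_s=\sqrt{m/2}\,R^m,\qquad c=c_s-z\ge0,\qquad k=k_s+\frac2mz,\qquad f=\frac2mc^2 .
\end{equation}

In both cases $k_y\ge0$, $r:=f^{1/m}\le a^2$, and $(k,f)=(k_s,R^{2m})$ near $y=0$. The residuals of the pair are
\[
e_1=k_t+(k^2+f-R''/R)_y,\qquad e_2=f_t+2kf_y+2mfk_y,\qquad e_3=(k_y+2\sigma k)_y .
\]
By \eqref{2.2}, they vanish for the stationary pair.

\begin{lemma}\label{l3.1}
For the pair \eqref{3.4},
\[
\|e_2\|_{L^1_y}+\sum_{j=1}^3\big(\|e_j\|_{L^2_y}+\|e_j\|_{L^\infty_y}\big)\le C\tau^{-7/6}.
\]
\end{lemma}

\begin{proof}
Let $\delta(y)=2(k_s-c_s)-s_1$ and $Z=z_t+(s_1+z/\kappa)z_y$. We have $2(k-c)=s_1+z/\kappa+\delta$. Subtracting the stationary relations gives
\[
e_1=\frac2m\big[Z+(\delta z)_y\big],\qquad
e_2=\frac{4c}m\Big[-Z-\delta z_y+\Big(\frac4mc_s'-mk_s'\Big)z\Big],\qquad
e_3=\frac2m\big[z_{yy}+2(\sigma z)_y\big].
\]
On the two halves of the definition of $z$,
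\[
Z=\pm\kappa\tau^{-5/3}\Big(\Lambda\Lambda'-\frac23\Lambda-\frac13\eta\Lambda'\Big)\Big|_{\eta=\eta_j},\qquad j=1,2 .
\]
Thus $Z$ and $z_{yy}$ are supported where $1\le\eta_j\le2$, a set of length $2\tau^{1/3}$. There $|Z|\le C\tau^{-5/3}$ and $|z_{yy}|\le C\tau^{-4/3}$. By \eqref{2.3} and \eqref{3.3}, all other terms vanish for $y\le\tau^{1/3}$ and are bounded by $C\tau^{-1}y^{-2}$. Integration gives the result.
\end{proof}

Set
\[
\rho=|u|^2,\qquad D=\partial_y-\sigma-ik,\qquad k_0=\frac J{a^2},\qquad\gamma=Du|_{y=0}=u_y|_{y=0}-\frac{\Phi'(0)}ah,
\]
and define the relative energy
\[
\E(t)=\int_\Omega\big(|u_x|^2+|Du|^2+G(\rho|r)\big).
\]
It is finite. Indeed, in case (A) we have $f=O(y^{-4})$ as $y\to\infty$, and in case (B) we have $D\Phi=0$ and $r=|\Phi|^2$.

\begin{prop}\label{p3.2}
For either reference pair,
\begin{align}
\E'+2k_0\|\gamma\|_\Sigma^2&+\int_\Omega k_y\big(4|Du|^2+2mG(\rho|r)\big)\nonumber\\
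&=-2\re\int_\Sigma\bar\gamma h_t+2k_0\int_\Sigma\big(|h_x|^2+G(|h|^2\,|\,a^2)\big)\nonumber\\
&\quad-\int_\Omega\big(2e_1\im(\bar uDu)+e_2(\rho-r)+2e_3\re(\bar uDu)\big).\label{3.5}
\end{align}
The last integral is zero in case (B). In case (A), its absolute value is at most $C\tau^{-7/6}(1+\E)$.
\end{prop}

\begin{proof}
Assume first that $u-U\in C^1_tH^2$. Let $\lambda=\sigma+ik$, $\zeta=Du$ and $D^*=-\partial_y-\bar\lambda$. Since
\[
u_{yy}=-D^*\zeta+2ik\zeta+(\lambda_y+\lambda^2)u,
\]
equation \eqref{2.1} takes the form $u_t=-i\mathcal H+Xu$, where
\[
\mathcal H=-u_{xx}+D^*\zeta+(\rho^m-f)u,\qquad Xu=-2k\zeta+nu,
\]
\[
n=-(k_y+2\sigma k)+i(R''/R-k^2+\nu-f).
\]
The function $n$ vanishes near $y=0$, and $n_y=-e_3+i(k_t-e_1)$. Also,
\[
Xu=-2ku_y-k_yu+i(2k^2+\im n)u .
\]
Differentiate $\E$ and integrate by parts. The term $-i\mathcal H$ in $u_t$ drops out, and we obtain
\begin{equation}\label{3.6}
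\E'=2\re\int_\Omega\overline{\mathcal H}\,Xu-2\re\int_\Sigma\bar\gamma h_t-\int_\Omega\big(2k_t\im(\bar u\zeta)+f_t(\rho-r)\big).
\end{equation}

We take the three terms of $\mathcal H$ in turn. Since $X$ commutes with $\partial_x$,
\[
-2\re\int_\Omega\bar u_{xx}Xu=-2\int_\Omega(k|u_x|^2)_y=2k_0\|h_x\|_\Sigma^2 .
\]
For the second term,
\begin{align*}
2\re\int_\Omega\overline{D^*\zeta}\,Xu
&=-2k_0\|\gamma\|_\Sigma^2+\int_\Omega(4\sigma k-2k_y)|\zeta|^2+2\re\int_\Omega\bar\zeta(n\zeta+n_yu)\\
&=-2k_0\|\gamma\|_\Sigma^2-\int_\Omega\big(4k_y|\zeta|^2+2e_3\re(\bar u\zeta)+2(e_1-k_t)\im(\bar u\zeta)\big).
\end{align*}
The third term has integrand $-2(\rho^m-f)(k\rho)_y$. By \eqref{3.1}, we have pointwise
\[
-2(\rho^m-f)(k\rho)_y-f_t(\rho-r)=-2(kG)_y-2mk_yG-e_2(\rho-r).
\]
Substitution in \eqref{3.6} proves \eqref{3.5}.

For a general solution, make this computation for $u^\varepsilon$ in \eqref{2.7}. The additional term is $2\im\int_\Omega\overline{\mathcal H}\mathcal R^\varepsilon$. After one integration by parts it is bounded by
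\[
C\big(\|u^\varepsilon_x\|+\|Du^\varepsilon\|+\|(|u^\varepsilon|^{2m}-f)u^\varepsilon\|+\|Du^\varepsilon\|_\Sigma\big)\|\mathcal R^\varepsilon\|_{H^1},
\]
which tends to zero in $L^1_t$. All other terms converge by Section 2.

Finally, in case (A) the circle has finite length, so \eqref{3.2} gives, for any function $e(y)$,
\begin{equation}\label{3.7}
\int_\Omega|e|(\rho+r)\le C\big(\|e\|_{L^1_y}+\|e\|_{L^\infty_y}\E\big).
\end{equation}
Use this with $e=e_2$, and, after the Cauchy--Schwarz inequality, with $e=e_1^2$ and $e=e_3^2$. Lemma \ref{l3.1} then gives the asserted bound.
\end{proof}

\section{Long-time behavior for propagating frequencies}

The following estimate does not require \eqref{1.4}.

\begin{prop}\label{p4.1}
Let $\nu>0$, and assume (A) or (B). The solution is global, and
\begin{equation}\label{4.1}
\E(T)+\int_0^T\|\gamma\|_\Sigma^2\,dt\le C\Big(1+\E(0)+\int_0^T\!\!\int_\Sigma\big(|h_t|^2+|h_x|^2+G(|h|^2\,|\,a^2)\big)\Big),
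\end{equation}
where $C$ depends only on $p,a,\nu$ and $\Sigma$.
\end{prop}

\begin{proof}
We have $k_0>0$, $k_y\ge0$ and $2|\gamma||h_t|\le k_0|\gamma|^2+k_0^{-1}|h_t|^2$. Since $\tau^{-7/6}$ is integrable, Proposition \ref{p3.2} and Gronwall's inequality give \eqref{4.1} on the maximal interval.

Now use \eqref{2.5} for $v=u-U$. In case (A), $\im(\bar vW)=0$. In case (B),
\[
|\im(\bar vW)|\le|\rho^m-R^{2m}|\,R\,|v|\le C\big(|v|^2+G(\rho|R^2)\big),
\]
as one sees by separating $|u|\le2a$ from $|u|>2a$. Together with \eqref{4.1}, this bounds $\|v\|$ on bounded time intervals. Since $Dv=Du$ and $v_x=u_x$, the same holds for $\|v\|_{H^1}$. Proposition \ref{p2.2} gives global existence.
\end{proof}

Under \eqref{1.4} the right side of \eqref{4.1} is bounded in $T$, because $G(|h|^2\,|\,a^2)\le C(|h_1|^2+|h_1|^p)$ and $H^1(\Sigma\times\R^+)\subset L^p$. Thus
\begin{equation}\label{4.2}
\sup_{t\ge0}\E(t)<\infty,\qquad\gamma\in L^2(\Sigma\times\R^+).
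\end{equation}
Since $u_y|_{y=0}-\Phi'(0)=\gamma+\Phi'(0)h_1/a$, this proves Theorem \ref{t1.2}(i) for $\nu>0$.

\begin{proof}[Proof of Theorem \ref{t1.3}]
For $t\ge1$, the difference $z(y,t)-c_\infty\vartheta(y/t)$ is $O(t^{-2/3})$ and vanishes for $y\ge s_2\tau$. Moreover, $r^{p/4}=(\sqrt{2/m}\,c)^{p/(p-2)}$ is a Lipschitz function of $c$ on bounded sets. With \eqref{2.3}, this gives
\[
|\sigma|+|k-K(y/t)|+|r^{p/4}-A(y/t)^{p/2}|\le C(1+y)^{-2}+Ct^{-2/3}\mathbf 1_{\{y\le Ct\}}.
\]
The right side is bounded in $L^2_y\cap L^\infty_y$, uniformly in $t\ge1$. Hence \eqref{1.5} follows from \eqref{4.2}, \eqref{3.2} and \eqref{3.7}, on returning to the original variables.

By \eqref{2.5},
\begin{equation}\label{4.3}
\frac d{dt}\|u\|^2=2k_0\|h\|_\Sigma^2+2\im\int_\Sigma\bar h\gamma .
\end{equation}
As $k_0a^2=J$ and $h_1,\gamma\in L^2(\Sigma\times\R^+)$, integration gives the first formula in \eqref{1.6}. The function $b^4(\nu-b^{2m})$ increases on $[0,a_*]$ and decreases afterwards, which gives the second.
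\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
Let $\nu=0$ and fix $\epsilon>0$. Then $\hat u=e^{i\epsilon t}u$ solves the equation in \eqref{2.1} with $\nu=\epsilon$ and boundary value $\hat h=e^{i\epsilon t}h$. Let $\Phi_\epsilon$, $k_0$, $\gamma$ and $\E$ refer to this problem. Proposition \ref{p4.1} gives global existence and $\E(t)\le C_\epsilon\tau$. In \eqref{3.5} we have
\[
-2\re(\bar\gamma\hat h_t)\le-2\epsilon\im(\bar{\hat h}\gamma)+k_0|\gamma|^2+k_0^{-1}|h_t|^2 .
\]
Adding $\epsilon$ times \eqref{4.3}, written for $\hat u$, cancels the first term on the right. Hence
\[
\frac d{dt}\big(\E+\epsilon\|u\|^2\big)+k_0\|\gamma\|_\Sigma^2\le2\epsilon k_0\|h\|_\Sigma^2+g_\epsilon(t)+C_\epsilon\tau^{-1/6},
\]
where $g_\epsilon\in L^1(\R^+)$ by \eqref{1.4}. Since $|\gamma|=\big|u_y|_{y=0}-\Phi_\epsilon'(0)h/a\big|$, it follows that
\[
\limsup_{T\to\infty}\frac1T\int_0^T\|u_y-\Phi_\epsilon'(0)\|_\Sigma^2\,dt\le2\epsilon\ell a^2 .
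\]
By \eqref{1.2} and \eqref{1.3}, $\Phi_\epsilon'(0)\to-\sqrt{2/p}\,a^{p/2}$ as $\epsilon\to0$. The theorem follows.
\end{proof}

\section{Long-time behavior for evanescent frequencies}

Let $\nu=-\mu^2<0$. By \eqref{2.4}, case (A) is contained in case (B), so we take $U=\Phi=R$ and use the stationary pair. Now $k=0$, and \eqref{3.5} has no dissipation. We recover it from \eqref{2.6}. The nonlinear terms in that identity have no sign, and two elementary lemmas are needed to control them. Write $\alpha=2m\ge1$.

\begin{lemma}\label{l5.1}
For $z\in\C$ and $\beta\ge0$, let $\theta=2(1+\beta)/\alpha$ and
\[
P(z,\beta)=\frac\alpha p(|z|^p-1)+(\theta-1)(|z|^\alpha-1)\re z+\theta\alpha(1-\re z).
\]
There are constants $c_0,C>0$, depending at most on $p$, such that
\begin{equation}\label{5.1}
3P\ge(2+c_0-e^\beta)|z-1|^2,\qquad P\ge-C(1+\beta)^\alpha|z-1|^2 .
\end{equation}
\end{lemma}

\begin{proof}
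For fixed $s=|z|$, both $P$ and $|z-1|^2$ are affine in $\re z$. It is therefore enough to consider $z=\pm s$. First,
\[
P(s,\beta)=\frac sp\big[\alpha s^{\alpha+1}-(\alpha+1)s^\alpha+1\big]+\Big(\theta-\frac1p\Big)\big[s(s^\alpha-1)-\alpha(s-1)\big].
\]
The first bracket is nonnegative by Young's inequality, and the second is at least $\alpha(s-1)^2$ by Bernoulli's inequality. Hence $P(s,\beta)\ge(s-1)^2$.

Next let $Q(s)=P(-s,\beta)$. For $s\le1$ we have $Q\ge-1-s+2(1+s)\ge\frac12(1+s)^2$. In both cases so far, \eqref{5.1} holds with any $c_0\le1/2$.

It remains to bound $Q(s)$ for $s\ge1$. We have
\[
Q(1)=4+4\beta,\qquad Q'(1)=2\alpha\ge2,\qquad Q''=\alpha(\alpha+1)s^{\alpha-1}(s+1-\theta).
\]
In particular $Q''\ge-C\theta^\alpha$, which gives the second inequality in \eqref{5.1}. For the first, put $d=(\alpha-1)(s+1)\ge0$, $M=2\beta+1-s$ and $\varkappa=9/20$. Since $\frac12+\log s\le\varkappa(s+1)$ for $s\ge1$,
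\[
Q''=(\alpha+1)s^{\alpha-1}(d-M),\qquad2\le(\alpha+1)s^{\alpha-1}\le2e^{\varkappa d}.
\]
Let $E_j(x)=\sum_{n\ge j}x_+^n/n!$. If $M\le0$, then $Q''\ge-2M$. If $M>0$, we maximize $e^{\varkappa d}(M-d)$ over $d\ge0$. In either case,
\[
Q''\ge-2M-\frac2\varkappa E_2(\varkappa M-1).
\]
Two integrations from $s=1$ yield
\[
Q\ge4+4\beta+2(s-1)-2\beta(s-1)^2+\frac{(s-1)^3}3-\frac{2(s-1)}{\varkappa^2}E_3(2\varkappa\beta-1).
\]
The function $e^{-x}E_3(x)$ is nondecreasing and $2\varkappa<1$, so $E_3(2\varkappa\beta-1)\le e^{-1}(2\varkappa)^3E_3(\beta)$. Let $\varrho=s+1\ge2$. Since $s-1\le\varrho^2/8$ and $6\varkappa<e$, the subtracted $E_3$ term is at most $\varrho^2E_3(\beta)/3$. Therefore
\[
\frac{3Q}{\varrho^2}+e^\beta-2\ge A_1-A_2\beta+\frac{\beta^2}2\ge A_1-\frac12(A_2)_+^2,
\]
where
\[
A_1=\varrho-7+\frac{18}\varrho-\frac8{\varrho^2},\qquad A_2=5-\frac{24}\varrho+\frac{12}{\varrho^2}.
\]
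If $2\le\varrho\le4$, then $A_2\le0$ and $A_1\ge\varrho+14/\varrho-7\ge2\sqrt{14}-7>0$. If $\varrho\ge4$, then
\[
A_1-\frac12(A_2)_+^2\ge\varrho-7+\frac{16}\varrho-\frac12\Big(5-\frac{21}\varrho\Big)^2=\frac{(2\varrho-7)(\varrho-8)^2+2\varrho+7}{2\varrho^2}.
\]
The last function has a positive infimum on $[4,\infty)$. This proves the lemma.
\end{proof}

The next lemma is equivalent to an inequality between means due to Alzer \cite{Alz}. We give a direct proof.

\begin{lemma}\label{l5.2}
For $\eta>0$, let $\beta_0=\eta\coth\eta-1$ and $Y=\cosh\eta-(\sinh\eta)/\eta$. Then $e^{\beta_0}\le1+Y$.
\end{lemma}

\begin{proof}
With $S=(\sinh\eta)/\eta$, we have $Y=S\beta_0$, $\eta S'=S\beta_0$ and $\eta\beta_0'=1+\beta_0-S^{-2}$. Hence
\[
\eta\big[Y'-(1+Y)\beta_0'\big]=\frac{S-1}{S^2}\big(S^2+S-1-\cosh\eta\big)=\frac{S-1}{S^2}\sum_{n\ge1}\frac{2^{2n+1}-4n(n+1)}{(2n+2)!}\eta^{2n}\ge0 .
\]
Thus $(1+Y)e^{-\beta_0}$ is nondecreasing, and its limit at $\eta=0$ is $1$.
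\end{proof}

\begin{prop}\label{p5.3}
Let $\nu<0$, and assume \eqref{1.4} and (B). Then the solution is global, and \eqref{4.2} and Theorem \ref{t1.2}(i) hold.
\end{prop}

\begin{proof}
Let $v=u-R$ and $N(T)^2=\int_0^T\|v_y\|_\Sigma^2\,dt$. The constants below may depend on the data but not on $T$. Since $\sigma\le-\mu$,
\[
\re\int_\Omega\bar vDv\ge\mu\|v\|^2-\tfrac12\|h_1\|_\Sigma^2 .
\]
By \eqref{1.4}, $\|h_1\|_\Sigma$ is bounded, so $\|v\|_{H^1}^2\le C(1+\E)$. Identity \eqref{3.5} reads $\E'=-2\re\int_\Sigma\bar\gamma h_t$. Therefore
\begin{equation}\label{5.2}
\sup_{t\le T}\big(\E(t)+\|v(t)\|_{H^1}^2\big)\le C(1+N(T)).
\end{equation}

With $\eta$ as in \eqref{2.4} and $0<\epsilon\le1$, choose
\[
w=\frac{\eta^2}{2(1+\epsilon\eta)^2},\qquad b=w_y=\frac{m\mu\,\eta}{(1+\epsilon\eta)^3},\qquad\beta=(1+\epsilon\eta)\eta\coth\eta-1 .
\]
Then $w$ is bounded, $w(0)>0$, and $-2w\sigma/b=2(1+\beta)/\alpha$. We claim that, for small $\epsilon$,
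\begin{equation}\label{5.3}
3P(z,\beta)\ge(1-Y(\eta))|z-1|^2\qquad\text{for all }\eta>0,\ z\in\C .
\end{equation}
For large $\eta$, uniformly in $\epsilon\le1$, this follows from the second inequality in \eqref{5.1}, because $Y$ grows exponentially. On the remaining bounded interval, choose $\epsilon$ so that $e^\beta\le e^{\beta_0}+c_0$, and use the first inequality in \eqref{5.1} and Lemma \ref{l5.2}. We fix this $\epsilon$.

Apply \eqref{2.6} with $W=\mu^2v+F(u)-F(R)$. The function
\[
\mathcal G=\mu^2|v|^2+\tfrac2p(|u|^p-R^p)-2R^{p-1}\re v
\]
satisfies $|\mathcal G|\le C(|v|^2+|v|^p)$. With $z=u/R$, direct computation gives
\begin{align*}
2\re(\overline Wv_y)&=\mathcal G_y-2\sigma R^p\big[(|z|^\alpha-1)\re z+\alpha(1-\re z)\big],\\
\re(\overline Wv)-\mathcal G&=R^p\big[\tfrac\alpha p(|z|^p-1)-(|z|^\alpha-1)\re z\big].
\end{align*}
Hence the integral over $\Omega$ on the right side of \eqref{2.6} equals $I-w(0)\int_\Sigma\mathcal G$, where
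\[
I=\int_\Omega\Big(2b|v_y|^2-\tfrac12b_{yy}|v|^2+bR^pP(u/R,\beta)\Big).
\]

Put $\psi=\sqrt b\,v$. An integration by parts shows that the first two terms of $I$ equal
\[
\int_\Omega\Big(2|\psi_y|^2+\tfrac12(\log b)_{yy}|\psi|^2\Big)+b_y(0)\|h_1\|_\Sigma^2 .
\]
We have $(\log b)_{yy}\ge-(m\mu)^2/\eta^2$. Using \eqref{5.3} and \eqref{2.4}, we obtain
\[
I\ge2\int_\Omega\Big(|\psi_y|^2+(m\mu)^2\Big[-\frac1{4\eta^2}+\lambda_0\frac{1-Y}{\sinh^2\eta}\Big]|\psi|^2\Big)-C\|h_1\|_\Sigma^2,\qquad\lambda_0=\frac{m+1}{6m^2}.
\]
Since $m\ge1/2$, we have $0<\lambda_0\le1$. The potential in this integral equals
\[
(1-\lambda_0)\frac{\partial_y^2\chi_1}{\chi_1}+\lambda_0\frac{\partial_y^2\chi_2}{\chi_2},\qquad\chi_1=\sqrt\eta,\quad\chi_2=\sqrt\eta\,\tanh(\eta/2).
\]
For each of the positive functions $\chi=\chi_1,\chi_2$,
\[
\int_\Omega\Big(|\psi_y|^2+\frac{\chi_{yy}}\chi|\psi|^2\Big)=\int_\Omega\chi^2\Big|\Big(\frac\psi\chi\Big)_y\Big|^2-\int_\Sigma\frac{\chi_y}\chi|\psi|^2 .
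\]
It follows that $I\ge-C\|h_1\|_\Sigma^2$.

Now integrate \eqref{2.6} over $[0,T]$. Apart from $w(0)N(T)^2$, the boundary terms are $O(1+N(T))$ by \eqref{1.4}. The left side is also $O(1+N(T))$, by \eqref{5.2}. Hence $w(0)N(T)^2\le C(1+N(T))$, and $N(T)$ is bounded. The conclusions follow from \eqref{5.2} and Proposition \ref{p2.2}.
\end{proof}

\section{Convergence near the boundary}

We now prove Theorem \ref{t1.2}(ii) for both signs of $\nu$. Fix $L>0$, and let $\Omega_L=\Sigma\times(0,L)$ and $v=u-\Phi$.

For large $t$ we have $D=\partial_y-\Phi'/\Phi$ on $[0,3L]$, so $(v/\Phi)_y=Du/\Phi$ there. Also $v_x=u_x$ and $v|_{y=0}=h_1$. Thus \eqref{4.2} and the trace theorem on the segments $x=\mathrm{const}$ give
\begin{equation}\label{6.1}
\sup_{t\ge0}\|v(t)\|_{H^1(\Omega_{3L})}<\infty,\qquad\sup_{x,t}\int_0^{3L}|v|^{2p-4}\,dy<\infty .
\end{equation}
Moreover,
\begin{equation}\label{6.2}
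|iv_t+\Delta v|\le C(1+|v|^{p-2})|v| .
\end{equation}

\begin{lemma}\label{l6.1}
Let $N\ge1$, $\lambda\in\R$ and $\psi(y)=\frac N2(4L-y)^2$. Suppose that $V\in H^2(0,3L)$ vanishes near $3L$, and let $Z=e^\psi V$. Then, with norms in $L^2(0,3L)$,
\[
4N\|Z'\|^2+4N^3L^2\|Z\|^2\le\|e^\psi(V''+\lambda V)\|^2+C_{N,L}\big((1+|\lambda|)|V(0)|^2+|V'(0)|^2\big).
\]
\end{lemma}

\begin{proof}
We have $e^\psi(V''+\lambda V)=Z_1+Z_2$, where $Z_1=Z''+(\psi'^2+\lambda)Z$ and $Z_2=-2\psi'Z'-NZ$. Integration by parts shows that $2\re\int Z_1\overline{Z_2}$ equals $4N\int(|Z'|^2+\psi'^2|Z|^2)$ plus terms at $y=0$ of the stated size. Since $|\psi'|\ge NL$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}(ii)]
Let $\chi(y)$ be smooth, equal to $1$ on $[0,2L]$ and zero near $3L$. For $T\ge1$, set
\[
\chi_T(t)=\min\{t_+,1\}\,e^{-|t-T|},\qquad V=\chi_T\chi v,\qquad Z=e^\psi V .
\]
By \eqref{1.4} and Theorem \ref{t1.2}(i), as $T\to\infty$,
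\[
V|_{y=0}\to0\ \text{ in }H^1(\Sigma\times\R),\qquad V_y|_{y=0}\to0\ \text{ in }L^2(\Sigma\times\R).
\]
The Fourier transform in $(x,t)$ turns $i\partial_t+\Delta$ into $\partial_y^2+\lambda$, where $\lambda=-\tau'-\xi'^2$ and $(\xi',\tau')$ are the dual variables. Note that $|\lambda|\le1+\tau'^2+\xi'^2$. Apply Lemma \ref{l6.1} and Plancherel's theorem, and use \eqref{6.1}, \eqref{6.2} and $|\chi_T'|\le\chi_T+e^{1-T}\mathbf 1_{[0,1]}$. With norms in $L^2(\Omega_{3L}\times\R)$, we obtain
\[
N\|Z_y\|^2+N^3L^2\|Z\|^2\le C\|(1+|v|^{p-2})Z\|^2+Ce^{2\psi(2L)}+o(1)
\]
as $T\to\infty$ for fixed $N$. Here $C$ is independent of $N$ and $T$, and the term $Ce^{2\psi(2L)}$ comes from the derivatives of $\chi$.

By \eqref{6.1} and the Sobolev inequality in $y$, the first term on the right is at most $C(\|Z\|^2+\|Z_y\|^2)$. It is absorbed by the left side when $N$ is large. Since $\psi\ge\psi(L)$ on $[0,L]$,
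\[
\limsup_{T\to\infty}\int_T^{T+1}\|v(t)\|_{L^2(\Omega_L)}^2\,dt\le Ce^{2\psi(2L)-2\psi(L)}=Ce^{-5NL^2}.
\]
Letting $N\to\infty$ shows that these integrals tend to zero.

By \eqref{6.1} and \eqref{6.2}, $v_t$ is bounded in $H^{-1}(\Omega_L)$. Interpolation with \eqref{6.1} shows that $v$ is uniformly continuous with values in $L^2(\Omega_L)$. Hence $\|v(t)\|_{L^2(\Omega_L)}\to0$. A further interpolation with \eqref{6.1} gives convergence in $H^s(\Omega_L)$ for every $s<1$.
\end{proof}

\end{document}
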